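\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\one}{\mathbf{1}}

\title{\bf Pin the Edges, Not the Spins: Log-Sobolev Inequalities and Cutoff for the Ising Model in Every Nonzero Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Glauber dynamics of the ferromagnetic Ising model on $\Z^d$ satisfies a log-Sobolev inequality in every dimension, at every temperature and in every nonzero external field. The constant is uniform over finite volumes with free, periodic or field-aligned boundary conditions, and the dynamics on these volumes exhibits cutoff. Earlier results in a field were confined to the regime of strong spatial mixing (SSM), which fails in dimension three at some low temperatures and nonzero fields.

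In place of SSM we use the observation of Shao and Shi that edge-deletion ratios stay bounded throughout the Lee--Yang region. The argument is not specific to lattices. For a subgraph-closed family of bounded degree, we show that a uniform log-Sobolev inequality holds at all temperatures and all nonzero fields if and only if the family is hyperfinite. In particular, Glauber dynamics in a nonzero field mixes in $O(n\log n)$ updates on all planar graphs of bounded degree.
\end{abstract}

\section{Introduction}

A reversible Markov chain with stationary distribution $\mu$ and Dirichlet form $\cE$ satisfies a \emph{log-Sobolev inequality} (LSI) with constant $C$ if $\Ent_\mu(g^2)\le C\,\cE(g)$ for every function $g$. For the Glauber dynamics of a spin system on $n$ sites, an LSI with $C$ independent of $n$ implies a spectral gap, hypercontractivity, and mixing in $O(n\log n)$ updates. The standard route to it is \emph{strong spatial mixing} (SSM), the exponential decay of correlations under all boundary conditions. On lattices, SSM is equivalent to an LSI that is uniform in the volume and the boundary condition~\cite{SZ92,LuYau93,MO94}.

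A finer property is \emph{cutoff}: the distance from equilibrium falls from near $1$ to near $0$ in a window negligible compared with the mixing time. Lubetzky and Sly~\cite{LS13} proved cutoff for the Ising model on the torus whenever SSM holds, and the LSI is a central ingredient of their proof. They later treated other boundary conditions~\cite{LS14}, and all temperatures above the critical one at zero field~\cite{LS16}.

The ferromagnetic Ising model on a graph $G=(V,E)$ has an edge activity $\beta\ge1$ and a vertex activity $\lambda>0$. A configuration receives a factor $\beta$ for each edge whose ends agree and a factor $\lambda$ for each $+$ spin. The external field is nonzero when $\lambda\ne1$, and by symmetry we take $\lambda<1$. On $\Z^d$ the Lee--Yang theorem~\cite{LY52} then excludes a phase transition, and the Gibbs measure is unique for every $\beta$~\cite{LM72}.

For $d=2$, SSM on squares holds in every nonzero field~\cite{SS95}, so the LSI and cutoff follow. For $d\ge3$, SSM and the LSI are known above the critical temperature~\cite{DSS23,BD24}, and when the field is large enough for the given temperature~\cite{MO94}. In the remaining region, Ott~\cite{Ott20} proved weak spatial mixing, which gives a spectral gap in infinite volume by~\cite{MO94}. To our knowledge, the LSI and cutoff have remained open there. They cannot be obtained from SSM in general. In dimension three, a wall of unfavoured spins undergoes layering transitions at low temperatures and small fields~\cite{Bas07}, and at these transitions SSM is false.

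Fixing a spin to $+$ can take the model out of the Lee--Yang region. Shao and Shi~\cite{SS25} exploited the fact that deleting or contracting an \emph{edge} does not. They showed that the edge-deletion ratio $Z_{G-e}/Z_G$ omits two values and is therefore uniformly bounded, and they deduced an approximation algorithm and SSM for the random cluster model. Dynamics that update edges or entire clusters are also known to be fast in a field~\cite{FGW23,CZ23,CJMYZ26}. Those results hold on expanders too, where single-spin dynamics can be exponentially slow, so they do not transfer to it directly. This leaves the following question: \textit{Is a nonzero field by itself enough for the log-Sobolev inequality and for cutoff?} We show that on lattices it is, and we determine the subgraph-closed families on which it is enough for the LSI.

\subsection*{Our contributions}

\begin{theorem}[Informal]
In every dimension, at every temperature and in every nonzero field, the Glauber dynamics of the ferromagnetic Ising model on the lattice satisfies a volume-independent LSI and exhibits cutoff.
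\end{theorem}

Our results allow inhomogeneous parameters. Fix $\beta\ge1$ and $0<\lmin\le\lambda<1$. We call parameters on $G$ \emph{admissible} if $\beta_e\in[1,\beta]$ for each edge and $\lambda_v\in[\lmin,\lambda]$ for each vertex.

A graph $H$ is \emph{$(\eps,K)$-hyperfinite} if one can delete at most $\eps|V(H)|$ edges so that every component has at most $K$ vertices. A family is \emph{hyperfinite} if for every $\eps>0$ there is a $K$ such that all its members are $(\eps,K)$-hyperfinite.

\begin{theorem}[LSI and hyperfiniteness]\label{thm:lsi}
Let $\cG$ be a family of finite graphs of maximum degree at most $\Delta$, closed under taking subgraphs.
\begin{enumerate}
\item[(i)] If $\cG$ is hyperfinite, then for all $\beta\ge1$ and $0<\lmin\le\lambda<1$ there is a constant $C$ such that the Glauber dynamics on every $G\in\cG$, with any admissible parameters, satisfies the LSI with constant $C$.
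\item[(ii)] If $\cG$ is not hyperfinite, then for $\lambda_v\equiv1/2$ and $\beta_e\equiv\beta$ sufficiently large, the optimal LSI constants are unbounded on $\cG$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Lattices and minor-free graphs]\label{cor:lattice}
Fix $\beta\ge1$ and $\lambda\in(0,1)$.
\begin{enumerate}
\item[(i)] For every $d$, the LSI holds with a single constant on all finite subsets of $\Z^d$ with free or $-$ boundary conditions, on all tori $(\Z/L\Z)^d$, and for the Gibbs measure on $\Z^d$.
\item[(ii)] On graphs of bounded degree that exclude a fixed minor, the LSI holds with a single constant, and the Glauber dynamics mixes in $O(n\log n)$ updates.
\end{enumerate}
\end{corollary}

Some restriction on the boundary condition is unavoidable, because an LSI uniform over all boundary conditions would imply SSM.

The proof of Theorem~\ref{thm:lsi}(i) has two steps. In the first, we bound the edge-deletion ratios in the manner of~\cite{SS25}, and deduce an LSI in which a move flips an entire $+$ cluster. This step works on all graphs of bounded degree, and we claim little novelty for its conclusion. The passage from zero-freeness to covariance bounds follows Chen, Liu and Vigoda~\cite{CLV24}. The entropy argument is a localization scheme in the sense of Chen and Eldan~\cite{CE22}. Chen, Ju, Miao, Yin and Zhang~\cite{CJMYZ26} used such a process on edges to analyse the Swendsen--Wang dynamics.

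In the second step we flip a cluster one spin at a time. The usual path argument~\cite{BKMP05} loses a factor exponential in the cutwidth. We avoid any loss depending on the cluster by growing the flipped set as a connected droplet whose boundary is small compared with its volume, so that the field pays for the boundary. The LSI also charges each cluster in proportion to its size. We recover that factor by showing that a constant fraction of the vertices can start such a droplet.

For cutoff, say that $G$ has \emph{growth exponent $D$} if every ball of radius $r$ has at most $(r+1)^D$ vertices. All subgraphs of $\Z^d$ and of $d$-dimensional tori have growth exponent $2d$. Let $d_{\rm TV}(t)$ be the worst-case total variation distance from equilibrium at time $t$, when each vertex is updated at rate one.

\begin{theorem}[Cutoff]\label{thm:cutoff}
Fix $D\ge1$, $\beta\ge1$ and $0<\lmin\le\lambda<1$. There is a constant $a$ with the following property. For any graphs with growth exponent $D$, admissible parameters and $n\to\infty$ vertices, there are times $t_*\in[\frac12\log n,\,a\log n]$ such that
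\[
d_{\rm TV}(t_*-a\log\log n)\to1\qquad\text{and}\qquad d_{\rm TV}(t_*+a\log\log n)\to0 .
\]
On the tori $(\Z/L\Z)^d$ with fixed uniform parameters, the spectral gaps converge to some $\gamma_\infty>0$, and $t_*=\frac{d}{2\gamma_\infty}\log L+O(\log\log L)$.
\end{theorem}

The deduction of cutoff uses the sparse update supports of Lubetzky and Sly~\cite{LS13,LS14}, and $t_*$ is defined as in~\cite{LS17}. We give the argument in full, in a form that needs the LSI only on subgraphs with free boundary.

\subsection*{Organization}

Section~\ref{sec:pre} fixes notation and states the standard facts we use. Section~\ref{sec:cluster} bounds the edge-deletion ratios and proves the LSI for cluster flips. Section~\ref{sec:lsi} passes to single-spin flips and proves Theorem~\ref{thm:lsi} and Corollary~\ref{cor:lattice}. Section~\ref{sec:cutoff} proves Theorem~\ref{thm:cutoff}.

\section{Preliminaries}\label{sec:pre}

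\subsection{Ising model and its clusters}

Let $G=(V,E)$ be a finite simple graph of maximum degree at most $\Delta\ge1$, with admissible parameters. We identify a configuration with its set $S$ of $+$ vertices. Write $\partial S=\partial_GS$ for the set of edges with exactly one end in $S$, and $\lambda_S=\prod_{v\in S}\lambda_v$. For $b\in\mathbb C^E$ let
\[
Z(b)=\sum_{S\subseteq V}\lambda_S\prod_{e\in\partial S}b_e .
\]
For $b\in[0,1]^E$, let $\mu_b$ be the probability distribution proportional to the summands. The Ising distribution $\mu$ is the case $b_e=1/\beta_e$. Setting $b_e=1$ deletes $e$, and setting $b_e=0$ contracts it.

The Edwards--Sokal coupling~\cite{ES88} adds a set $\omega\subseteq E$ of \emph{open} edges:
\begin{equation}\label{eq:es}
\P(S,\omega)=\frac{\lambda_S}{Z(b)}\prod_{e\in\omega}(1-b_e)\prod_{e\notin\omega}b_e\cdot\one[\omega\cap\partial S=\varnothing].
\end{equation}
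Its first marginal is $\mu_b$. The components of $(V,\omega)$ are called \emph{clusters}. Given $\omega$, each cluster $C$ is independently $+$ with probability $\lambda_C/(1+\lambda_C)\le1/2$ and is $-$ otherwise. Hence the event $\mathsf A_e=\{e\notin\partial S\}$ satisfies
\begin{equation}\label{eq:half}
\mu_b(\mathsf A_e)\ge1/2\qquad\text{for all }b\in[0,1]^E .
\end{equation}

\subsection{Glauber dynamics and functional inequalities}

In the Glauber dynamics each vertex, at rate one, resamples its spin from $\mu$ conditioned on the other spins. We write $P_t$ for the transition kernel and $\gamma$ for the spectral gap. The Dirichlet form is
\[
\cE(g)=\sum_{T\subseteq V}\sum_{v\notin T}\frac{\mu(T)\mu(T+v)}{\mu(T)+\mu(T+v)}\bigl(g(T+v)-g(T)\bigr)^2 .
\]
Testing with a function of one spin shows that $\gamma\le1$. Since $\mu(T+v)\ge\lmin\beta^{-\Delta}\mu(T)$,
\begin{equation}\label{eq:rates}
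\sum_{T}\sum_{v\notin T}\mu(T)\bigl(g(T+v)-g(T)\bigr)^2\le\bigl(1+\beta^\Delta/\lmin\bigr)\,\cE(g).
\end{equation}

For $f\ge0$ let $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$. Relative entropy is denoted by $\KL$. It satisfies $\KL(\nu\|\mu)\ge\nu(Y)-\log\mu(e^Y)$ for every real function $Y$. We use two results from~\cite{DS96}.

\begin{fact}\label{fact:product}
Let $\xi_1,\dots,\xi_k\in\{0,1\}$ be independent, with $\P(\xi_i=1)/\P(\xi_i=0)=a_i\in(0,1)$. Let $\xi^{i}$ be $\xi$ with its $i$th coordinate set to $0$. Then
\[
\Ent(g^2)\le\sum_i\frac{\log(1/a_i)}{1-a_i}\;\E\Bigl[\xi_i\bigl(g(\xi)-g(\xi^{i})\bigr)^2\Bigr].
\]
\end{fact}

This is the two-point LSI combined with tensorization. The coefficient is at most $1+\log(1/a_i)$.

\begin{fact}\label{fact:mixing}
If a finite reversible chain satisfies the LSI with constant $C$, then $\gamma\ge2/C$. Moreover, for $t\ge t_0:=C\log\log(e^e/\min_x\mu(x))$,
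\[
\max_{x,y}\bigl|P_t(x,y)/\mu(y)-1\bigr|\le e^{2-\gamma(t-t_0)} .
\]
\end{fact}

\subsection{Hyperfinite families}

Graphs of bounded degree that exclude a fixed minor form a hyperfinite family~\cite{AST90,BSS10}. For other families we use the following criterion.

\begin{lemma}\label{lem:peel}
Let $\cG$ be closed under subgraphs. Suppose that for every $\eps>0$ there is a $K$ such that every nonempty $H\in\cG$ has a nonempty vertex set $A$ with $|A|\le K$ and $|\partial_HA|\le\eps|A|$. Then $\cG$ is hyperfinite. In particular, the graphs with growth exponent $D$ form a hyperfinite family.
\end{lemma}

\begin{proof}
Delete $\partial_HA$ and repeat in $H-A$. At most $\eps|V(H)|$ edges are deleted in total.

The graphs with growth exponent $D$ are closed under subgraphs and have degree at most $\Delta=2^D$. Choose $R$ with $(1+\eps/\Delta)^R>(R+1)^D$. Around any vertex, some ball $B_r$ with $r<R$ satisfies $|B_{r+1}|\le(1+\eps/\Delta)|B_r|$. Then $|\partial B_r|\le\eps|B_r|$ and $|B_r|\le R^D$.
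\end{proof}

We also use the standard bound that, in a graph of maximum degree $\Delta$, a vertex lies in at most $(e\Delta)^j$ connected sets of size $j$.

\section{Log-Sobolev Inequality for Cluster Flips}\label{sec:cluster}

This section makes no assumption on $G$ beyond the degree bound. Put
\[
r=\lambda^{1/\Delta},\qquad\eta=(1-r)^2/3,\qquad
\mathcal U_\delta=\{b\in\mathbb C^E:\operatorname{dist}(b_e,[0,1])\le\delta\text{ for all }e\}.
\]

\begin{proposition}\label{prop:cluster}
Let $(S,\omega)$ have the law~\eqref{eq:es} with $b_e=1/\beta_e$. Then for every $g$,
\[
\Ent_\mu(g^2)\le\beta^{40/\eta^2}\Bigl(1+\log\frac1\lmin\Bigr)\,\mathcal W(g),
\quad\text{where}\quad
\mathcal W(g)=\E\sum_{\text{clusters }C\subseteq S}|C|\bigl(g(S)-g(S\setminus C)\bigr)^2 .
\]
\end{proposition}

\subsection{Uniform bound of the edge-deletion ratio}

We need a version of the Lee--Yang theorem with slightly complex edge weights. It is a case of Ruelle's extension~\cite{Rue71}, proved by Asano contraction~\cite{Asa70}.

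\begin{lemma}\label{lem:zerofree}
$Z(b)\ne0$ for all $b\in\mathcal U_\eta$.
\end{lemma}

\begin{proof}
Let $|x|,|y|\le r$ and $c\in[0,1]$. Since $|c+x|\le|1+cx|$, we have
\[
|1+c(x+y)+xy|\ge|1+cx|\,(1-|y|)\ge(1-r)^2>2\eta .
\]
So $1+b_e(x+y)+xy\ne0$. Give each half-edge its own variable and multiply these polynomials over all edges. The product is multi-affine, and it is nonzero when all variables have modulus at most $r$.

Suppose $a_0+a_1z_1+a_2z_2+a_3z_1z_2\ne0$ whenever $|z_1|\le r_1$ and $|z_2|\le r_2$. Substituting $z_i=r_iw$ gives a polynomial in $w$ without roots in the closed unit disk, so $|a_0|>|a_3|r_1r_2$. Hence $a_0+a_3z\ne0$ for $|z|\le r_1r_2$.

Use this operation to merge all variables at each non-isolated vertex $v$ into one variable $z_v$, and multiply by $1+z_v$ for each isolated vertex. The result is $\sum_S\prod_{v\in S}z_v\prod_{e\in\partial S}b_e$. It is nonzero at $z_v=\lambda_v$, because $0<\lambda_v\le r^\Delta\le r^{\deg v}$.
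\end{proof}

Let $Q_e(b)=Z(b)^{-1}\,\partial Z(b)/\partial b_e$. Since $Z$ is affine in $b_e$, the edge-deletion ratio is
\[
Z(b)|_{b_e=1}\,/\,Z(b)=1+(1-b_e)Q_e(b).
\]
As in~\cite{SS25}, changing one edge weight keeps us in the zero-free region, and this forces the ratio to omit values.

\begin{lemma}[uniform bound]\label{lem:ratio}
For every edge $e$ we have $|Q_e|\le2/\eta$ on $\mathcal U_{\eta/2}$, and $\sum_{f\in E}|\partial Q_e/\partial b_f|\le8/\eta^2$ on $\mathcal U_{\eta/4}$.
\end{lemma}

\begin{proof}
Let $b\in\mathcal U_{\eta/2}$. Adding $z$ to $b_e$ multiplies $Z$ by $1+zQ_e(b)$. By Lemma~\ref{lem:zerofree} this factor is nonzero for $|z|\le\eta/2$, so $|Q_e(b)|<2/\eta$.

Now let $b\in\mathcal U_{\eta/4}$, and choose $u_f$ of modulus one with $u_f\,\partial Q_e/\partial b_f\ge0$ at $b$. The function $z\mapsto Q_e(b+zu)$ is analytic and bounded by $2/\eta$ on $|z|\le\eta/4$. Cauchy's estimate for its derivative at $0$ gives the second claim.
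\end{proof}

\subsection{Relative entropy controls the edge marginals}

\begin{lemma}\label{lem:marginals}
For every $b\in[0,1]^E$ and every distribution $\nu\ll\mu_b$,
\[
\sum_{e\in E}\bigl(\nu(\mathsf A_e)-\mu_b(\mathsf A_e)\bigr)^2\le\frac{20}{\eta^2}\KL(\nu\|\mu_b).
\]
\end{lemma}

\begin{proof}
Let $\chi_e=\one[e\in\partial S]$, $a_e=\nu(\chi_e)-\mu_b(\chi_e)$ and $s_e=\eta^2a_e/10$. Then $|s_e|\le\eta/4$. Put $Y=\sum_e\chi_e\log(1+s_e)$ and $b'_e=b_e(1+s_e)$, so that $\mu_b(e^Y)=Z(b')/Z(b)$.

The segment from $b$ to $b'$ is nonnegative and lies in $\mathcal U_{\eta/4}$. Along it, the Hessian of $\log Z$ is symmetric with absolute row sums at most $8/\eta^2$, by Lemma~\ref{lem:ratio}. Its operator norm therefore obeys the same bound. Since $b_eQ_e(b)=\mu_b(\chi_e)$, Taylor's theorem gives
\[
\log\mu_b(e^Y)\le\sum_es_e\,\mu_b(\chi_e)+\frac4{\eta^2}\sum_es_e^2 .
\]
Using $\log(1+s)\ge s-s^2$ for $|s|\le1/2$, we obtain
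\[
\KL(\nu\|\mu_b)\ge\nu(Y)-\log\mu_b(e^Y)\ge\sum_es_ea_e-\frac5{\eta^2}\sum_es_e^2=\frac{\eta^2}{20}\sum_ea_e^2 .\qedhere
\]
\end{proof}

\subsection{Revealing the clusters conserves entropy}

\begin{lemma}\label{lem:conserve}
With $(S,\omega)$ as in Proposition~\ref{prop:cluster}, every $f=f(S)\ge0$ satisfies
\[
\Ent_\mu f\le\beta^{40/\eta^2}\,\E\bigl[\Ent(f\mid\omega)\bigr].
\]
\end{lemma}

\begin{proof}
By continuity and scaling we may assume $f>0$ and $\mu(f)=1$. Edges with $\beta_e=1$ play no role, so we may assume $J_e:=\log\beta_e>0$ for all $e$.

Given $S$, open each edge $e\notin\partial S$ after an independent exponential time of rate $J_e$. Let $\omega_t$ be the set of edges open at time $t\in[0,1]$. Then $(S,\omega_1)$ has the law~\eqref{eq:es}. By Bayes' rule, the law $\mu_{t,\omega}$ of $S$ given $\omega_t=\omega$ is $\mu_b$ with
\[
b_e=0\quad(e\in\omega),\qquad b_e=\beta_e^{-(1-t)}\quad(e\notin\omega).
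\]
So~\eqref{eq:half} and Lemma~\ref{lem:marginals} apply to it. Also $\mu_{t,\omega+e}=\mu_{t,\omega}(\,\cdot\mid\mathsf A_e)$.

Let $F_t(\omega)=\mu_{t,\omega}(f)$ and $\nu_{t,\omega}=f\mu_{t,\omega}/F_t(\omega)$. Let $p_t$ be the law of $\omega_t$. Then $q_t=p_tF_t$ is the law of $\omega_t$ when $S$ is drawn from $f\mu$. Define
\[
\Phi(t)=\sum_\omega p_t(\omega)\Ent_{\mu_{t,\omega}}f
=\sum_\omega q_t(\omega)\KL(\nu_{t,\omega}\|\mu_{t,\omega})
=\Ent_\mu f-\sum_\omega q_t(\omega)\log F_t(\omega).
\]
This function is continuous on $[0,1]$ and differentiable on $(0,1)$. It satisfies $\Phi(0)=\Ent_\mu f$ and $\Phi(1)=\E[\Ent(f\mid\omega)]$.

Abbreviate $x_e=\nu_{t,\omega}(\mathsf A_e)$ and $y_e=\mu_{t,\omega}(\mathsf A_e)$. Averaging the forward equation over $S$ shows that, for $e\notin\omega$, mass flows from $\omega$ to $\omega+e$ at rate $p_t(\omega)J_ey_e$ under $p_t$, and at rate $q_t(\omega)J_ex_e$ under $q_t$. Moreover $F_t(\omega+e)=F_t(\omega)\,x_e/y_e$. Since $\sum_\omega q_t'(\omega)=0$,
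\[
-\Phi'(t)=\sum_\omega\bigl(q_t'(\omega)\log F_t(\omega)-p_t'(\omega)F_t(\omega)\bigr)
=\sum_\omega q_t(\omega)\sum_{e\notin\omega}J_e\Bigl(x_e\log\frac{x_e}{y_e}-x_e+y_e\Bigr).
\]
The last bracket is at most $(x_e-y_e)^2/y_e$, which is at most $2(x_e-y_e)^2$ by~\eqref{eq:half}. Lemma~\ref{lem:marginals} now gives $-\Phi'(t)\le40\eta^{-2}(\log\beta)\,\Phi(t)$. Integrating over $[0,1]$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
Apply Lemma~\ref{lem:conserve} to $f=g^2$. Given $\omega$, apply Fact~\ref{fact:product} to the cluster spins, whose odds are $\lambda_C$. The coefficient of $C$ is at most $1+\log(1/\lambda_C)\le|C|\,(1+\log(1/\lmin))$.
\end{proof}

\section{Log-Sobolev Inequality for the Glauber Dynamics}\label{sec:lsi}

\subsection{Droplets can start from many vertices}

\begin{lemma}\label{lem:order}
Let $\eps\in(0,1]$. Let $H$ be a connected graph with $m$ vertices and maximum degree at most $\Delta$ that is $\bigl(\eps^2/(32\Delta^2),K\bigr)$-hyperfinite. Then at least $m/(2\Delta)$ vertices $x$ have the following property. There is an ordering $x=x_1,\dots,x_m$ of $V(H)$ in which every prefix $A_k=\{x_1,\dots,x_k\}$ is connected in $H$ and satisfies
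\[
|\partial_HA_k|\le\eps k+\Delta K .
\]
\end{lemma}

\begin{proof}
The case $m=1$ is trivial, so let $m\ge2$. Hyperfiniteness gives a partition of $V(H)$ into connected pieces $P$ of size at most $K$ with $\sum_P|\partial_HP|\le\eps^2m/(16\Delta^2)$. Call a piece \emph{good} if $|\partial_HP|\le\eps|P|/2$, and call the vertices of the other pieces \emph{bad}. There are at most $\eps m/(8\Delta^2)$ bad vertices. From now on we regard each bad vertex as a piece of its own.

Fix a spanning tree of $H$ and a closed walk that traverses each tree edge twice. Extend it periodically to $(w_i)_{i\in\Z}$. The period is $2(m-1)\ge m$, and each vertex occurs at most $\Delta$ times per period. Call a time $i$ bad if $w_i$ is bad. There are at most $\eps m/(8\Delta)$ bad times per period.

Put $\delta=\eps/(4\Delta)$. Call $i$ \emph{safe} if, for every $j\ge1$, at most $\delta j$ of the times $i,\dots,i+j-1$ are bad. Each unsafe time starts an interval in which bad times have density more than $\delta$, and by periodicity these intervals can be chosen of bounded length. Scanning from left to right, we can cover the unsafe times in $N$ consecutive periods by disjoint intervals of this kind. Their total length is at most $\delta^{-1}\bigl(N\eps m/(8\Delta)+O(1)\bigr)$. Letting $N\to\infty$ shows that at most $m/2$ times per period are unsafe. So at least $m/2$ are safe, and at least $m/(2\Delta)$ vertices occur at safe times.

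Follow the walk from a safe time. Whenever it first visits a piece, list all vertices of that piece, beginning with the visited vertex and keeping the listed part of the piece connected. All pieces are visited within one period, and every prefix $A$ of the resulting list is connected.

Suppose the last piece meeting $A$ was first visited at the $j$th position of the walk. The first $j$ positions lie in $A$ and use each tree edge at most twice, so $j\le2|A|$. Every bad vertex of $A$ occurs among these positions, so $A$ has at most $2\delta|A|$ bad vertices. They contribute at most $2\Delta\delta|A|=\eps|A|/2$ edges to $\partial_HA$. The good pieces contained in $A$ contribute at most $\eps|A|/2$. At most one piece is partly listed, and it contributes at most $\Delta K$.
\end{proof}

\subsection{Flipping a cluster one spin at a time}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}(i)]
By Proposition~\ref{prop:cluster}, it suffices to bound $\mathcal W(g)$ by a constant multiple of $\cE(g)$. Choose $\theta\in(0,1)$ and then $\eps\in(0,1]$ so that
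\begin{equation}\label{eq:choice}
(1+\theta\beta)^\Delta\le\lambda^{-1/4}\qquad\text{and}\qquad\theta^{-\eps}\le\lambda^{-1/4}.
\end{equation}
Choose $K$ so that every member of $\cG$ is $\bigl(\eps^2/(32\Delta^2),K\bigr)$-hyperfinite.

A cluster $C$ of $\omega$, together with its open edges, is a connected member of $\cG$. For each pair $(\omega,C)$, fix a set $X\subseteq C$ of starting vertices, and an ordering for each $x\in X$, as in Lemma~\ref{lem:order}. Denote the prefixes by $A_k^x$, with $A_0^x=\varnothing$. We have $|C|\le2\Delta|X|$ and $\sum_kk^{-2}\le2$. So for $C\subseteq S$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:path}
|C|\bigl(g(S)-g(S\setminus C)\bigr)^2\le4\Delta\sum_{x\in X}\sum_{k=1}^{|C|}k^2\bigl(g(S\setminus A^x_{k-1})-g(S\setminus A^x_k)\bigr)^2 .
\end{equation}

Multiply by $\P(S,\omega)$ and sum. The terms on the right are indexed by tuples $(S,\omega,C,x,k)$. For such a tuple write $A=A_k^x$, let $v$ be its last vertex, and set
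\[
T=S\setminus A,\qquad F=\omega\cap\partial_GA,\qquad\omega'=\omega\setminus F .
\]
The difference in~\eqref{eq:path} is then $g(T+v)-g(T)$, and we have the following three properties.
\begin{enumerate}
\item The set $A$ is connected by open edges, so it is the cluster of $v$ in $\omega'$. Hence $(T,\omega',v,F,x)$ determines $A$, then $S$, $\omega$, $C$ and $k$.
\item We have $x\in A$ and $F\subseteq\partial_GA$. By Lemma~\ref{lem:order}, $|F|\le\eps k+\Delta K$.
\item No edge of $\omega'$ lies in $\partial_GT$. So~\eqref{eq:es} gives
\[
\P(S,\omega)=\P(T,\omega')\,\lambda_A\prod_{e\in F}(\beta_e-1)\le\P(T,\omega')\,\lambda^k\beta^{|F|}.
\]
\end{enumerate}

Fix $(T,\omega',v)$, which fixes $A$ and $k$. There are at most $k$ choices of $x$. By~\eqref{eq:choice}, the sum over the possible sets $F$ satisfies
\[
\sum_F\beta^{|F|}\le\theta^{-\eps k-\Delta K}\sum_{F\subseteq\partial_GA}(\theta\beta)^{|F|}
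\le\theta^{-\eps k-\Delta K}(1+\theta\beta)^{\Delta k}\le\theta^{-\Delta K}\lambda^{-k/2}.
\]
Therefore
\[
\mathcal W(g)\le4\Delta\,\theta^{-\Delta K}\Bigl(\sup_{k\ge1}k^3\lambda^{k/2}\Bigr)\sum_{T,\omega'}\P(T,\omega')\sum_{v\notin T}\bigl(g(T+v)-g(T)\bigr)^2 .
\]
The supremum is finite because $\lambda<1$. Summing over $\omega'$ and applying~\eqref{eq:rates} completes the proof.
\end{proof}

\subsection{Hyperfiniteness is necessary}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}(ii)]
By Lemma~\ref{lem:peel} there is an $\eps>0$ with the following property. For every $k\ge1$, some nonempty $H\in\cG$ satisfies $|\partial A|>\eps|A|$ for all nonempty $A$ with $|A|\le\Delta k+1$. Let $\lambda=1/2$, and let $\beta$ be so large that $2e\Delta\beta^{-\eps}\le1/4$. Put $n=|V(H)|$ and $w(A)=2^{|A|}\beta^{-|\partial A|}$. For each vertex $v$ and each $j\le\Delta k+1$,
\begin{equation}\label{eq:peierls}
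\sum_{A\ni v\text{ connected},\ |A|=j}w(A)\le4^{-j}.
\end{equation}

Let $\Omega$ be the set of configurations in which every connected component of $-$ vertices has size at most $k$. The weight $\lambda^{|S|}\beta^{-|\partial S|}$ of a configuration equals $2^{-n}\prod_Aw(A)$, where $A$ runs over these components. Since $Z\ge1$, inequality~\eqref{eq:peierls} gives
\[
0<\mu(\Omega)\le2^{-n}\exp\Bigl(n\sum_{j\ge1}4^{-j}\Bigr)\le e^{-n/3}.
\]
Hence $\Ent_\mu(\one_\Omega)\ge\mu(\Omega)\,n/3$.

A pair $(T,v)$ contributes to $\cE(\one_\Omega)$ only if $T\notin\Omega$ and $T+v\in\Omega$, and it contributes at most $\mu(T)$. In that case the $-$ component $A$ of $v$ in $T$ satisfies $k<|A|\le\Delta k+1$. Moreover $T\cup A\in\Omega$ and $\mu(T)=\mu(T\cup A)\,w(A)$. The triple $(T\cup A,A,v)$ determines $(T,v)$, so
\[
\cE(\one_\Omega)\le\mu(\Omega)\,n\sum_{j>k}4^{-j}=4^{-k}\mu(\Omega)\,n/3 .
\]
The LSI constant of $H$ is thus at least $4^k$, and $k$ was arbitrary.
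\end{proof}

\subsection{Lattices and minor-free graphs}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
Finite subgraphs of $\Z^d$ and tori have growth exponent $2d$, so Lemma~\ref{lem:peel} and Theorem~\ref{thm:lsi}(i) apply. A $-$ boundary condition only replaces $\lambda$ by values $\lambda_v\in[\lambda\beta^{-2d},\lambda]$.

The Gibbs measure on $\Z^d$ is unique, so it is the limit of the measures on boxes with free boundary. If $g$ depends on finitely many spins, both sides of the LSI are continuous functions of the marginal on a fixed finite set. The inequality for such $g$ therefore passes to the limit.

For (ii), the family is hyperfinite and closed under subgraphs. Since $\mu(S)\ge(\lmin\beta^{-\Delta}/2)^n$ for all $S$, Fact~\ref{fact:mixing} gives mixing in time $O(\log n)$, which is $O(n\log n)$ updates.
\end{proof}

\section{Cutoff on Graphs of Polynomial Growth}\label{sec:cutoff}

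In this section $G$ has growth exponent $D$, admissible parameters and $n$ vertices, with $n$ large. Constants depend only on $D,\beta,\lmin,\lambda$. We write $B(v,r)$ for balls, $B(W,r)$ for neighbourhoods of sets, and $\|\cdot\|$ for total variation distance. Put
\[
\ell=\log n,\qquad R=\lceil\ell^2\rceil,\qquad\Gamma=(10R+1)^D .
\]
Every ball of radius $10R$ has at most $\Gamma$ vertices.

For $U\subseteq V$, let $\mu^U$ and $P_t^U$ be the Ising distribution and the Glauber kernel of the induced graph $G[U]$, with free boundary. By Theorem~\ref{thm:lsi}(i) and Fact~\ref{fact:mixing}, there are constants $c,C_1>0$ such that its gap $\gamma_U$ lies in $[c,1]$ and
\begin{equation}\label{eq:uniform}
\max_{x,y}\bigl|P^U_t(x,y)/\mu^U(y)-1\bigr|\le(|U|+1)^{C_1}e^{-\gamma_Ut}\qquad\text{for }t\ge C_1\log(|U|+1).
\end{equation}
We can therefore fix a time $s=O(\log\log n)$ such that
\begin{equation}\label{eq:local}
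\max_{x,y}\bigl|P^U_s(x,y)/\mu^U(y)-1\bigr|\le\Gamma^{-4}\qquad\text{whenever }|U|\le\Gamma^3 .
\end{equation}

\subsection{Monotone coupling and locality}

Give each vertex a Poisson clock of rate one, and give each ring an independent uniform mark in $[0,1]$. At a ring, the spin becomes $+$ if the mark is at most the conditional probability of $+$, and becomes $-$ otherwise. This couples the dynamics on all graphs $G[U]$ from all initial states. On each graph the coupling preserves inclusion of configurations.

A \emph{long chain} is a sequence of $R$ rings at increasing times, in which consecutive rings occur at adjacent vertices.

\begin{lemma}\label{lem:speed}
A time interval of length at most $\ell^{3/2}$ contains a long chain with probability at most $n^{-10}$. Suppose it contains none, and let $B(v,R)\subseteq U$. If the dynamics on $G$ and on $G[U]$ agree on $U$ at the start of the interval, then they agree at $v$ at its end.
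\end{lemma}

\begin{proof}
The expected number of long chains is at most $n(\Delta\ell^{3/2})^R/R!\le n^{-10}$. A ring at $u\in U$ can produce a disagreement only if $u$ has a disagreeing neighbour or a neighbour outside $U$. Tracing a disagreement at $v$ backwards in time thus leads to a vertex with a neighbour outside $U$. That vertex is at distance at least $R$ from $v$, so there is a long chain.
\end{proof}

Let $X_t^+$ and $X_t^-$ be the dynamics on $G$ from the all-$+$ and all-$-$ states. Define
\[
m_t(v)=\P\bigl(X_t^+(v)\ne X_t^-(v)\bigr),\qquad M(t)=\sum_vm_t(v)^2,\qquad t_*=\inf\{t:M(t)\le1\}.
\]
By monotonicity, $m_t(v)=\P(X_t^+(v)=+)-\P(X_t^-(v)=+)$. By continuity, $M(t_*)=1$. The clock at $v$ has not rung by time $t$ with probability $e^{-t}$, so $m_t(v)\ge e^{-t}$ and $t_*\ge\ell/2$. Inequality~\eqref{eq:uniform} with $U=V$ gives $t_*=O(\ell)$.

\begin{lemma}\label{lem:drop}
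$M(t_*+s)\le3\Gamma^{-6}$ and $M(t_*-s)\ge\Gamma^6/3$.
\end{lemma}

\begin{proof}
Let $U=B(v,R)$. The states $X_t^+$ and $X_t^-$ differ somewhere on $U$ with probability at most $\sum_{u\in U}m_t(u)$. Continue both for time $s$ with the dynamics on $G[U]$. By~\eqref{eq:local}, the probability of ending with $+$ at $v$ varies by at most $\Gamma^{-4}$ over initial states. With Lemma~\ref{lem:speed}, this gives
\[
m_{t+s}(v)\le\Gamma^{-4}\sum_{u\in B(v,R)}m_t(u)+2n^{-10}.
\]
Squaring, applying Cauchy--Schwarz and summing over $v$ yields $M(t+s)\le2\Gamma^{-6}M(t)+8n^{-19}$. Take $t=t_*$ and $t=t_*-s$.
\end{proof}

\subsection{Lower bound}

\begin{lemma}\label{lem:lower}
$d_{\rm TV}(t_*-s)\to1$.
\end{lemma}

\begin{proof}
Let $t=t_*-s$, $M=M(t)$ and $Y(S)=\sum_{v\in S}m_t(v)$. Then $\E Y(X_t^+)-\E Y(X_t^-)=M$. So one of these two means differs from $\mu(Y)$ by at least $M/2$.

By Lemma~\ref{lem:speed}, two spins of $X_t^+$ at distance more than $2R$ have covariance $O(n^{-10})$, and the same holds for $X_t^-$. Hence $Y(X_t^\pm)$ has variance at most $\Gamma M+O(n^{-8})$. Under $\mu$, the variance of $Y$ is at most $\cE(Y)/c\le M/c$. Chebyshev's inequality gives $d_{\rm TV}(t)\ge1-O(\Gamma/M)$, which tends to $1$ by Lemma~\ref{lem:drop}.
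\end{proof}

\subsection{Upper bound}

\begin{lemma}\label{lem:upper}
$d_{\rm TV}(t_*+3s)\to0$.
\end{lemma}

\begin{proof}
Let $t_j=t_*+js$. It suffices to show that $\|P_{t_3}(x,\cdot)-P_{t_3}(y,\cdot)\|\to0$ uniformly in $x$ and $y$.

\emph{The last interval forgets all but a sparse set.} Let $\Xi$ denote the rings and marks in $(t_2,t_3]$. Run the dynamics on $G[B(v,R)]$ over this interval from the all-$+$ and all-$-$ states, and call $v$ \emph{unsettled} if the two runs end with different spins at $v$. By monotonicity and~\eqref{eq:local}, this has probability at most $\Gamma^{-4}$. These events are independent for vertices at pairwise distance more than $2R$.

Join two unsettled vertices if their distance is at most $6R$, and let $W_1,W_2,\dots$ be the resulting components. Put $k=\lceil\ell\rceil\le\Gamma$. Suppose $|W_i|>k\Gamma$, and take a maximal subset of $W_i$ with pairwise distances more than $2R$. It has more than $k$ points, and it is connected when points at distance at most $10R$ are joined. It therefore contains $k$ points that are connected in this sense. A union bound shows that this happens for some $i$ with probability at most $n(e\Gamma)^k\Gamma^{-4k}=o(1)$.

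We may thus fix a value of $\Xi$ that has no long chain and for which $|W_i|\le\Gamma^2$ for all $i$. The earlier rings and marks are independent of $\Xi$. By Lemma~\ref{lem:speed} and monotonicity, the state at time $t_3$ is now a fixed function of the state at time $t_2$ on $\bigcup_iB(W_i,R)$.

\emph{The remaining regions are independent.} Let $U_i=B(W_i,2R)$ and $V_i=B(W_i,3R)$. The sets $V_i$ are disjoint, and $|U_i|\le\Gamma^3$. Starting from $x$, run the dynamics on $G[V_i]$ until time $t_1$. Then restrict the state to $U_i$ and run the dynamics on $G[U_i]$ until time $t_2$. Let $\rho_i^x$ and $\nu_i^x=\rho_i^xP_s^{U_i}$ be the laws on $U_i$ at times $t_1$ and $t_2$.

These runs are independent for different $i$. By Lemma~\ref{lem:speed}, with probability at least $1-2n^{-10}$ they all agree with the true dynamics on $B(W_i,R)$ at time $t_2$. So it remains to compare $\bigotimes_i\nu_i^x$ with $\bigotimes_i\nu_i^y$.

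\emph{Comparing the products.} The monotone coupling and Lemma~\ref{lem:speed} give
\[
\|\rho_i^x-\rho_i^y\|\le\delta_i:=\sum_{u\in U_i}m_{t_1}(u)+n^{-10}.
\]
By~\eqref{eq:local}, the densities of $P_s^{U_i}$ with respect to $\mu^{U_i}$ take values in $[1/2,3/2]$. So the densities of $\nu_i^x$ and $\nu_i^y$ are at least $1/2$ and differ pointwise by at most $\delta_i$. Relative entropy is bounded by the $\chi^2$-divergence, so $\KL(\nu_i^x\|\nu_i^y)\le2\delta_i^2$. By Pinsker's inequality, Cauchy--Schwarz and Lemma~\ref{lem:drop},
\[
\Bigl\|\bigotimes_i\nu_i^x-\bigotimes_i\nu_i^y\Bigr\|^2\le\sum_i\delta_i^2\le2\Gamma^3M(t_1)+2n^{-19}\le6\Gamma^{-3}+2n^{-19}\to0 .\qedhere
\]
\end{proof}

\subsection{Cutoff location on the torus}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Since $d_{\rm TV}$ is nonincreasing, Lemmas~\ref{lem:lower} and~\ref{lem:upper} prove the first assertion.

For the second, let $\gamma_r$ be the gap on the torus of side $r$, and let $m_t^{(r)}$ be the common value of $m_t(v)$ there. Applying $P_t$ to an eigenfunction shows that $e^{-\gamma_rt}\le\max_{x,y}\|P_t(x,\cdot)-P_t(y,\cdot)\|$. The monotone coupling bounds the right side by $r^dm_t^{(r)}$. Together with~\eqref{eq:uniform}, this gives
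\begin{equation}\label{eq:rate}
\log m_t^{(r)}=-\gamma_rt+O(\log r)\qquad\text{for }t\ge C_1\log(r^d+1).
\end{equation}

Let $r'\ge r$ and $t\le\sqrt r$. Balls of radius $\rho=\lfloor r/2\rfloor-1$ induce the same graph in both tori. The argument of Lemma~\ref{lem:speed}, applied to chains ending at one vertex, gives $|m_t^{(r)}-m_t^{(r')}|\le2(2dt)^\rho/\rho!\le e^{-\rho}$ for large $r$. Since $m_t^{(r)}\ge e^{-\sqrt r}$, we obtain
\begin{equation}\label{eq:compare}
\log m_t^{(r')}=\log m_t^{(r)}+O(1).
\end{equation}

Taking $t=\sqrt r$ in~\eqref{eq:rate} and~\eqref{eq:compare} gives $|\gamma_r-\gamma_{r'}|=O(r^{-1/2}\log r)$ for $r\le r'\le2r$. Summing over dyadic scales, $\gamma_r$ converges to some $\gamma_\infty\ge c$, and $|\gamma_r-\gamma_\infty|=O(r^{-1/2}\log r)$.

Finally, let $n=L^d$, and take $r=\lceil\ell^4\rceil$, $r'=L$ and $t=t_*$. The identity $M(t_*)=1$ says that $m^{(L)}_{t_*}=n^{-1/2}$. By~\eqref{eq:rate} and~\eqref{eq:compare},
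\[
\tfrac12\log n=\gamma_rt_*+O(\log\ell)=\gamma_\infty t_*+O(\log\log n).\qedhere
\]
\end{proof}

\end{document}
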